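\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\rings}{\mathrm{rings}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{\textbf{Sublinear Mixing of the Swendsen-Wang Dynamics\\ for General Graphs at All Temperatures}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture of Peres asserts that the Swendsen-Wang dynamics for the ferromagnetic Ising model mixes in $O(n^{1/4})$ steps on every $n$-vertex graph and at every temperature. Sublinear bounds on the mixing time have been available only for special graphs, at high temperature, or with an external field.

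We prove that the mixing time from the worst initial configuration is $O(n^{2/3})$ on every graph and at every temperature, with an absolute constant. The main step is an entropy inequality which shows that the relative entropy decays as $O(n/t)$. To prove it we explore the clusters one at a time, and make an auxiliary Ising model imitate the observed exploration by adjusting a complex external field. The Lee--Yang theorem shows that this can be done cheaply whenever the chain dissipates little entropy. A spectral estimate, derived from the same exploration, completes the argument.
\end{abstract}

\section{Introduction}

The ferromagnetic Ising model on a graph $G=(V,E)$ with $n$ vertices is the distribution
\[
\mu(\sigma)\;\propto\;\exp\Big(\sum_{\{u,v\}\in E}J_{uv}\sigma_u\sigma_v\Big),\qquad \sigma\in\{+1,-1\}^V,
\]
where the couplings $J_{uv}$ are nonnegative. The standard case is $J_{uv}=\beta$, the inverse temperature. Single-site Markov chains for $\mu$ can be exponentially slow when $\beta$ is large. The Swendsen-Wang (SW) dynamics \cite{SW,ES} avoids their bottleneck by updating whole clusters. It moves from a configuration $\sigma$ as follows.
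\begin{enumerate}
\item Every edge $\{u,v\}$ with $\sigma_u=\sigma_v$ is declared open independently with probability $1-e^{-2J_{uv}}$. Let $\omega$ be the set of open edges.
\item Every \emph{cluster}, that is, every connected component of $(V,\omega)$, receives an independent uniform spin.
\end{enumerate}

Long, Nachmias, Ning and Peres \cite{LNNP} showed that on the complete graph at the critical temperature this chain mixes in $\Theta(n^{1/4})$ steps. Peres conjectured that no instance is slower; see \cite{BCV}.

Sharp bounds are known away from criticality. On bounded-degree graphs in the tree uniqueness region, Blanca, Chen and Vigoda \cite{BCV} proved that the relaxation time is $\Theta(1)$, and the mixing time was later shown to be $O(\log n)$ \cite{BCCPSV}. With a nonzero external field, Chen, Ju, Miao, Yin and Zhang \cite{CJMYZ} obtained $O(\log n)$ mixing on bounded-degree graphs at every temperature, improving on \cite{FGW}.

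Much less is known in general. Guo and Jerrum \cite{GJ} gave the first polynomial bound, which is $O(n^{10})$. Recently Feng, Guo and Zhang \cite{FGZ} showed that the single-edge random-cluster dynamics mixes in $O(n|E|\log|E|)$ steps. With Ullrich's comparison theorem \cite{Ull}, their analysis gives relaxation time $O(n|E|)$ for the SW dynamics, and passing to the mixing time costs another polynomial factor. Both results go through a chain that changes one edge per step, so neither can give a sublinear bound. We analyze the SW dynamics directly.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for every $n$-vertex graph and all couplings $J_{uv}\ge0$, the mixing time of the Swendsen-Wang dynamics is at most $Cn^{2/3}$.
\end{thm}

\noindent
To our kn	owledge this is the first sublinear bound on the mixing time that holds for all graphs. It needs no assumption on the degrees, the temperature or the initial configuration. External fields of a common sign are covered by adding one vertex to the graph. We do not reach the conjectured exponent $1/4$, which remains open.

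A spectral gap cannot by itself give a sublinear mixing time, because the conversion costs a factor of order $n$. The heart of the paper is therefore an inequality that is effective far from equilibrium. Let $P$ be the transition matrix of the chain, and let $H(\cdot\mid\cdot)$ denote relative entropy.

\begin{thm}\label{thm:entropy}
For every graph, all couplings $J_{uv}\geq 0$ and every distribution $\nu$, the entropy loss $\delta=H(\nu\mid\mu)-H(\nu P\mid\mu)$ satisfies
\begin{equation}\label{eq:entropy}
H(\nu P\mid\mu)^2\le C\,\delta\,(n+\delta).
\end{equation}
Consequently, if $H(\nu\mid\mu)\le 41n$, then $H(\nu P^t\mid\mu)\le Cn/t$ for all $t\ge1$.
\end{thm}

\noindent
Here and below $C$ is an absolute constant whose value may change. The condition $H(\nu\mid\mu)\le41n$ holds for the all-plus configuration, and it is reached from any configuration in $O(\log n)$ steps with good probability (Lemma~\ref{lem:burn}). Thus the entropy per vertex decays at a rate independent of $n$, even at a critical point. Inequality \eqref{eq:entropy} has the shape of the HWI inequality of Otto and Villani \cite{OV} on a nonnegatively curved space of diameter $\sqrt n$, although our proof uses no curvature.

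After $n^{2/3}$ steps the entropy is $O(n^{1/3})$. We remove what is left with the following auxiliary estimate, which alone would give mixing time $O(n^{4/3})$.

\begin{thm}\label{thm:gap}
For every graph and all couplings $J_{uv}\ge 0$, the relaxation time of the Swendsen-Wang dynamics is at most $Cn^{1/3}$.
\end{thm}

The proof has three components. First, we reveal each cluster in continuous time, so that the conditional law of the spins is always a ferromagnetic Ising model with a nonnegative field. This is a localization scheme in the sense of Chen and Eldan \cite{CE}; the SW dynamics was placed in that framework in \cite{CJMYZ}. We then allow an auxiliary model to carry an extra field, chosen adaptively. When the cluster is complete the true field vanishes, and the spin-flip symmetry yields exact identities for the extra field.

Second, we use these identities to compare the explorations under $\nu$ and under $\mu$. Where the cluster grows too slowly under $\nu$, a real extra field suffices, and a cubic term in the identity bounds its size. Where the cluster grows too fast, that cubic term has the wrong sign. An imaginary field reverses the sign, and a real field is added when needed to stay clear of the Lee--Yang zeros. The correlation inequality of Ding, Song and Sun \cite{DSS} then returns us to $\mu$.

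Third, the infinitesimal version of the cubic term is a third cumulant. Combined with H\"older's inequality over the at most $n$ vertices of a cluster, it gives the exponent in Theorem~\ref{thm:gap}.

Section~\ref{sec:background} collects the standard results that we use. In Section~\ref{sec:sw} we deduce Theorem~\ref{thm:main} from Theorems~\ref{thm:entropy} and~\ref{thm:gap}, and we set up the exploration. Those two theorems are proved in Sections~\ref{sec:entropy} and~\ref{sec:gap}.

\section{Background}\label{sec:background}

\noindent\textbf{Ising models with fields.}\ \ Put $J_{uv}=0$ for non-edges. For $U\subseteq V$ and a field $h\in\mathbb C^U$, let
\[
Z_U(h)=\sum_{\sigma\in\{\pm1\}^U}\exp\Big(\sum_{\{u,v\}\subseteq U}J_{uv}\sigma_u\sigma_v+h\cdot\sigma\Big),
\qquad m_v(h)=\frac{\partial \log Z_U(h)}{\partial h(v)} .
\]
For real $h$, let $\mu_{U,h}$ be the corresponding Gibbs distribution, so that $m_v(h)$ is the mean of $\sigma_v$. Under $\mu_{U,h}$, vertices outside $U$ are given spin $+1$.

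\medskip\noindent\textbf{Correlation inequalities.}\ \ We write $\kappa(X,X',X'')$ for the joint third cumulant, and $\kappa(X)=\kappa(X,X,X)$.
\begin{itemize}
\item[(FKG)] For real $h$ we have $\Cov(\sigma_u,\sigma_v)\ge0$ \cite{FKG}. Hence $m_v$ is increasing in $h$, and $m_v(h)\ge0$ if $h\ge0$.
\item[(GHS)] For $h\ge0$ we have $\kappa(\sigma_u,\sigma_v,\sigma_{v'})\le0$ \cite{GHS}. Hence $s\mapsto m_v(h+sy)$ is concave on $[0,\infty)$ if $y\geq0$.
\item[(DSS)] For $h\ge0$ and real $y$ we have $m_v(y+h)-m_v(y-h)\le m_v(h)-m_v(-h)$ \cite[Theorem~1.1]{DSS}. Equivalently, $m_v(h+y)+m_v(h-y)\le2m_v(h)$.
\end{itemize}

\noindent\textbf{The Lee--Yang theorem.}\ \ If $\re h(v)>0$ for all $v\in U$, then $Z_U(h)\ne0$ \cite{LY}. On this domain we use the holomorphic branch of $\log Z_U$ that is real for real fields. We also have $\re m_v(h)>0$ there. Indeed, up to a nonzero factor, $Z_U$ is an affine function $Z_++Z_-e^{-2h(v)}$ with no zero for $|e^{-2h(v)}|<1$. So $R=e^{-2h(v)}Z_-/Z_+$ has modulus less than one, and $m_v=(1-R)/(1+R)$.

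Let $\Lambda(y)=\log\big(Z_U(y)/Z_U(0)\big)$. Then
\begin{align}
&\Lambda(-y)=\Lambda(y) &&\text{for real }y,\label{eq:sym}\\
&\re\Lambda(y)\le\Lambda(\re y),\qquad \im\Lambda(y)\ge0 &&\text{if }\re y>0,\ \im y\ge0.\label{eq:complex}
\end{align}
The first inequality is the triangle inequality. The second holds because the derivative of $\im\Lambda(\re y+is\im y)$ in $s$ is $\sum_v\im y(v)\re m_v\geq0$. Finally, for real $y\ge0$, Newman's product formula \cite{New} gives numbers $\vartheta_j>0$ with finite sum such that
\begin{equation}\label{eq:product}
\Lambda(zy)=\sum\nolimits_j\log(1+\vartheta_jz^2),\qquad z\in\mathbb R.
\end{equation}

\noindent\textbf{Mixing and relaxation times.}\ \ The mixing time $\Tmix$ is the least $t$ such that $P^t(\sigma,\cdot)$ is within $1/4$ of $\mu$ in total variation for every $\sigma$. Let $\sigma\sim\mu$ and generate $\omega$ by step~1. Given $\omega$, the clusters have independent uniform spins \cite{ES}. Hence $PF=\E[\E[F\mid\omega]\mid\sigma]$, and $P$ is reversible and positive semidefinite. The relaxation time $\Trel$, the inverse of the spectral gap, is the best constant in
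\[
\Var_\mu F\le\Trel\cdot\mathcal E(F),\qquad\text{where }\mathcal E(F)=\E\Var(F\mid\omega).
\]
If $\nu\le B\mu$, then $\nu P^t$ is within $\sqrt B\,e^{-t/\Trel}$ of $\mu$ in total variation; see \cite{LP}.

\medskip\noindent\textbf{Point processes.}\ \ We call the points of a counting process \emph{rings}. We use three standard facts \cite{Bre}, for bounded intensities on a bounded time interval. Let $\lambda$ be the intensity and $f$ a bounded predictable process. First, $\E\sum_\rings f=\E\int f\lambda\,dt$. Second, if $f>-1$, then
\begin{equation}\label{eq:girsanov}
\prod\nolimits_\rings(1+f)\cdot\exp\Big(-\int f\lambda\,dt\Big)
\end{equation}
has mean one, and it is the density of the law with intensity $(1+f)\lambda$. Third, the law with intensity $\ell$ has relative entropy $\E\int d(\ell,\lambda)\,dt$ with respect to the law with intensity $\lambda$, the expectation being under the former. Here
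\[
d(\ell,\lambda)=\ell\log(\ell/\lambda)-\ell+\lambda .
\]
We have $0\le d(\ell,\lambda)\le(\ell-\lambda)^2/\lambda$, and $d(\ell,\lambda)\ge(\ell-\lambda)_+^2/4$ when $\ell\le2$.

\section{Swendsen-Wang dynamics}\label{sec:sw}

We begin by showing that the chain quickly leaves configurations of very small probability.

\begin{lemma}\label{lem:burn}
From any initial configuration, after $\lceil\log_2(20n^2)\rceil$ steps the chain is, with probability at least $19/20$, at a configuration $\sigma$ with $\mu(\sigma)\ge e^{-41n}$.
\end{lemma}

\begin{proof}
Let $\Phi(\sigma)=\sum_{\{u,v\}}\min(J_{uv},20n)\Ind[\sigma_u\ne\sigma_v]\le10n^3$. Implement step~1 by opening each agreeing edge at rate $2J_{uv}$ during the time interval $[0,1]$. Clusters merge at rate twice the total coupling of the agreeing edges that join different clusters. This total decreases in time, and there are fewer than $n$ merges, so its mean at time $1$ is at most $n/2$. (This is the sampling argument of \cite{KKT}.)

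An edge between different clusters disagrees after step~2 with probability $1/2$. Therefore $P\Phi\le\Phi/2+n/4$, and after the stated number of steps $\E\Phi\le n$. So $\Phi(\sigma)<20n$ with probability at least $19/20$. In that case the disagreeing edges have total coupling less than $20n$, and $\mu(\sigma)\ge2^{-n}e^{-40n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:burn}, at a cost of $1/20$ in total variation we may start from a point mass with relative entropy at most $41n$. By Theorem~\ref{thm:entropy}, the law $\nu$ after $\lceil n^{2/3}\rceil$ steps has $H=H(\nu\mid\mu)\le Cn^{1/3}$. Let $f=\nu/\mu$ and $K=20(H+1)$. Since $\E_\nu(\log f)_+\le H+1$, we have $\nu(f>e^K)\le1/20$. Conditioned on $f\le e^K$, the law $\nu$ is at most $2e^K\mu$. By Theorem~\ref{thm:gap}, this conditioned law comes within $1/20$ of $\mu$ after $CK\Trel\le Cn^{2/3}$ further steps. The total error is at most $3/20$.
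\end{proof}

\subsection{Exploring a cluster}

A \emph{system} is a pair $(U,h)$ with $U\subseteq V$ and $h\in[0,\infty)^U$. Think of $h$ as the couplings between $U$ and a root of spin $+1$. An \emph{exploration} of the system uses a hidden configuration $\sigma\sim\mu_{U,h}$. It produces systems $(U_t,h_t)$, starting from $(U,h)$, as follows.
\begin{enumerate}
\item While $h_t\neq0$, an \emph{active} vertex $v_t$ with $h_t(v_t)>0$ is chosen, by a rule that depends only on the past observations.
\item The field at $v_t$ decreases at unit speed, and a clock rings at rate $1+s_t$, where $s_t=\sigma_{v_t}$.
\item At a ring, $v_t$ is removed from $U_t$, and $J_{v_tu}$ is added to the field of each remaining vertex $u$.
\end{enumerate}
Only the rings are observed, and $\F_t$ denotes the history up to time $t$. The exploration ends at the bounded time $\zeta$ when the field vanishes. There are at most $|U|$ rings, and $S=U\setminus U_\zeta$ is the set of removed vertices. In all our rules the active vertex is piecewise constant, with switches that can accumulate only at $\zeta$. Quantities summed over rings are evaluated just before the ring.

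\begin{lemma}\label{lem:explore}
Given $\F_t$, the configuration $\sigma$ has law $\mu_{U_t,h_t}$. Hence the rings have intensity $\lambda_t=1+m_{v_t}(h_t)\in[1,2]$. Moreover, whatever the rule, $S$ has the same law given $\sigma$ as the cluster of the root (without the root) in step~1 of the SW dynamics.
\end{lemma}

\begin{proof}
A period $dt$ without a ring has likelihood $e^{-(1+s_t)dt}$, which lowers the field at $v_t$ by $dt$. A ring has likelihood proportional to $1+s_t$, which fixes $\sigma_{v_t}=+1$. This proves the first statement.

For the last one, view each edge $\{u,v\}$ as an interval of length $J_{uv}$ carrying a Poisson process of rate $1+\sigma_u\sigma_v$. Step~1 opens the edges that carry a point. The exploration scans the edges that leave the known part of the cluster, and $h_t(v)$ is the total unscanned length leading to $v$.
\end{proof}

We can also run the exploration when $\sigma$ has an arbitrary law of full support on $\{\pm1\}^U$. Then $(U_t,h_t)$ and $\lambda_t$ denote the same functions of the observations as before, but the true intensity is $\ell_t=1+\E[s_t\mid\F_{t-}]\in(0,2)$. We define the \emph{defect}
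\begin{equation}\label{eq:defect}
w_t=\ell_t-1-\Pr[v_t\in S\mid\F_{t-}]\in[-2,1].
\end{equation}
If $\sigma\sim\mu_{U,h}$, then $\ell=\lambda$ and $w=0$, because the spins outside $S$ are symmetric given $\F_\zeta$.

\subsection{Tilting the exploration}

A \emph{control} is a bounded predictable complex process $b_t$ together with a real number $\varepsilon$. We require either that $b$ is real, or that $\re b\ge0$ and $\varepsilon>0$. The control defines an extra field and a tilted intensity:
\[
y_t(u)=\varepsilon+\int_0^tb_{t'}\Ind[v_{t'}=u]\,dt',\qquad \lambda^b_t=1+m_{v_t}(h_t+y_t).
\]
Here the magnetization is computed on $U_t$. The control $-b$ is understood to start from $-\varepsilon$, so its extra field is $-y_t$. Let $\Lambda(y_\zeta)$ be computed on $U_\zeta$, and put
\begin{equation}\label{eq:G}
G(b)=\ell\log(\lambda^b/\lambda)+\lambda-(1-b)\lambda^b-b\ell .
\end{equation}

\begin{lemma}\label{lem:tilt}
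For every control, $\E\int_0^\zeta\big(G(b)+bw\big)\,dt=\E\Lambda(y_\zeta)$, up to a real error of size at most $2|\varepsilon|n$. If $b<1$ is real, then with $\chi(b)=-\log(1-b)-b$,
\begin{equation}\label{eq:Greal}
G(b)=d(\ell,\lambda)-d\big(\ell,(1-b)\lambda^b\big)+\ell\chi(b).
\end{equation}
\end{lemma}

\begin{proof}
Consider the logarithm of the $\mu_{U_t,h_t}$-mean of $e^{y_t\cdot\sigma}$, namely
\[
\Psi_t=\sum_{u\in U\setminus U_t}y_t(u)+\log Z_{U_t}(h_t+y_t)-\log Z_{U_t}(h_t).
\]
Between rings its derivative is $(b-1)(\lambda^b-1)+(\lambda-1)=\lambda-(1-b)\lambda^b-b$. At a ring it jumps by $\log(\lambda^b/\lambda)$. In the complex case this is the principal branch, by analytic continuation from real fields and since $\re\lambda^b>1$. Also $|\Psi_0|\le|\varepsilon|n$ and $\Psi_\zeta=\varepsilon|S|+\int b\,\Ind[v_t\in S]\,dt+\Lambda(y_\zeta)$. Hence, up to the stated error,
\[
\sum_\rings\log(\lambda^b/\lambda)+\int\big(\lambda-(1-b)\lambda^b\big)dt=\int b\,\big(1+\Ind[v_t\in S]\big)dt+\Lambda(y_\zeta).
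\]
Take expectations. By \eqref{eq:defect}, the integral on the right has mean $\E\int b(\ell-w)\,dt$. Formula \eqref{eq:Greal} is a rearrangement of \eqref{eq:G}.
\end{proof}

\section{Proof of Theorem~\ref{thm:entropy}}\label{sec:entropy}

By continuity we may assume that $\nu$ has full support. Let $\sigma\sim\nu$ and explore all the clusters in stages. Fix an order on $V$ and start with $U=V$. In each stage, remove the first vertex $r$ from $U$. Then explore the system $(U,J_{r\,\cdot})$ with hidden spins $(\sigma_r\sigma_u)_{u\in U}$, always activating the first vertex of positive field. Repeat until $U$ is empty.

Let $\xi$ be the record of all the observations. Write $\nu_\xi$ and $\mu_\xi$ for its law when $\sigma\sim\nu$ and when $\sigma\sim\mu$. The record determines the partition into clusters. When $\sigma\sim\mu$, the clusters have independent uniform spins given $\xi$, by Lemma~\ref{lem:explore}. Let $\sigma'\sim\nu P$ be obtained from $\xi\sim\nu_\xi$ by step~2 of the dynamics. By the chain rule and the data processing inequality,
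\begin{equation}\label{eq:chain}
H(\nu P\mid\mu)+D=H(\nu_\xi\mid\mu_\xi)\le H(\nu\mid\mu).
\end{equation}
Here $D$ is the relative entropy of the law of $(\sigma',\xi)$ with respect to the law $\pi$ of a sample of $\nu P$ together with a fresh exploration of that sample. In particular $0\le D\le\delta$.

Write $\av f$ for the expectation, under $\nu$, of the integral of $f_t$ over all the stages. Put $T=\av1$ and $W=\av{w^2}$. Since $\lambda\ge1$,
\begin{equation}\label{eq:KL}
H(\nu_\xi\mid\mu_\xi)=\av{d(\ell,\lambda)}\le\av{(\lambda-\ell)_+^2}+\av{(\ell-\lambda)_+^2}.
\end{equation}
The theorem will follow from three lemmas.

\begin{lemma}\label{lem:defect}
$W\le8D$ and $T\le2n+4W$.
\end{lemma}

\begin{lemma}\label{lem:below}
$\av{(\lambda-\ell)_+^2}\le C\sqrt{TW}$.
\end{lemma}

\begin{lemma}\label{lem:above}
$\av{(\ell-\lambda)_+^2}\le C\sqrt{TW}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
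Inequality \eqref{eq:entropy} follows from \eqref{eq:chain}, \eqref{eq:KL} and the three lemmas. Now let $H_t=H(\nu P^t\mid\mu)$ and suppose that $H_0\le41n$. Then \eqref{eq:entropy} gives $H_{t+1}^2\le Cn(H_t-H_{t+1})$. If $H_{t+1}\ge H_t/2$, this implies $H_{t+1}^{-1}-H_t^{-1}\ge1/(2Cn)$. Otherwise $H_{t+1}^{-1}-H_t^{-1}\ge H_t^{-1}\ge1/(41n)$. Summing over $t$ gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:defect}]
Let $f=w/4$, so that $|f|\le1/2$, and put
\[
X=\sum_\rings\log(1+f)-\int f\,(1+\sigma'_r\sigma'_{v_t})\,dt ,
\]
where $r$ is the root of the current stage. By \eqref{eq:girsanov}, $e^X$ has mean one under $\pi$. Hence $\E X\le D$ under the true law of $(\sigma',\xi)$. Under that law $\E[\sigma'_r\sigma'_{v_t}\mid\xi]=\Ind[v_t\in S]$, where $S$ is the set removed in the current stage. Using $\log(1+f)\ge f-f^2$ and $\ell\le2$, we get
\[
D\ge\av{\ell\log(1+f)-f(\ell-w)}\ge\av{fw-2f^2}=W/8 .
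\]
Next, $\ell<1/2$ implies $|w|>1/2$. So $1\le2\ell+4w^2$, and $\av\ell\le n$ is the mean number of rings.
\end{proof}

Two elementary bounds will be used in both of the remaining proofs. Since $W\le4T$,
\begin{equation}\label{eq:holder}
W\le2\sqrt{TW}\qquad\text{and}\qquad\av{|w|^{3/2}}\le T^{1/4}W^{3/4}\le2\sqrt{TW}.
\end{equation}
Also, for $b\in[0,1)$ we have $\chi(b)-\chi(-b)\ge2b^3/3$, and therefore
\begin{equation}\label{eq:young}
\ell\big(\chi(b)-\chi(-b)\big)+2bw\;\ge\; b^3/6-4|w|^{3/2}.
\end{equation}
For $\ell\ge1/2$ this follows from $b^3/6-2b|w|\ge-\frac83|w|^{3/2}$. For $\ell<1/2$ it follows from $|w|>1/2$.

The controls below are restarted at each stage, and $\Lambda[b]$ denotes the expected sum of $\Lambda(y_\zeta)$ over the stages. Each control is a bounded function of $\lambda^b_t$ and $\ell_t$ that is locally Lipschitz in $\lambda^b_t$. It is therefore well defined, by an ordinary differential equation for $y_t$.

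\subsection{Clusters that grow too slowly}

\begin{proof}[Proof of Lemma~\ref{lem:below}]
Take $\varepsilon=0$ and the real control $b=(1-\ell/\lambda^b)_+\in[0,1)$. By \eqref{eq:sym}, $\Lambda[b]=\Lambda[-b]$. Apply Lemma~\ref{lem:tilt} to $b$ and to $-b$, and subtract:
\[
\av{d\big(\ell,(1+b)\lambda^{-b}\big)-d\big(\ell,(1-b)\lambda^b\big)}+\av{\ell\big(\chi(b)-\chi(-b)\big)+2bw}=0 .
\]
The first integrand is nonnegative. Indeed, if $b>0$ then $(1-b)\lambda^b=\ell$, and if $b=0$ then $\lambda^{-b}\le\lambda^b\le\ell$ by (FKG). So \eqref{eq:young} gives $\av{b^3}\le24\av{|w|^{3/2}}\le24\,T^{1/4}W^{3/4}$. By (FKG) again, $(\lambda-\ell)_+\le(\lambda^b-\ell)_+=b\lambda^b\le2b$. Finally $\av{b^2}\le T^{1/3}\av{b^3}^{2/3}\le C\sqrt{TW}$.
\end{proof}

\subsection{Clusters that grow too fast}

\begin{proof}[Proof of Lemma~\ref{lem:above}]
Fix $\varepsilon>0$ and a parameter $L>0$. We use a complex control $b=b_1+ib_2$. By the Lee--Yang theorem we may write
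\[
\lambda^b=\alpha(1+i\tan\varphi),\qquad \alpha>1,\quad|\varphi|<\pi/2 .
\]
Let $\varrho=\varphi\cot\varphi\in(0,1]$, and define
\begin{equation}\label{eq:feedback}
g=(\ell\varrho-\alpha)_+,\qquad b_1=\Big(1-\frac{\ell\varrho}{\alpha}\Big)_+,\qquad b_2=Lg .
\end{equation}
Thus $b_1\in[0,1)$, $g\in[0,1)$, and $\alpha':=(1-b_1)\alpha=\ell\varrho-g$. Since $y_t$ stays in a compact subset of $\{\re y>0\}$, all the processes below are bounded. We will use
\[
1-\varrho\ge\varphi^2/3\qquad\text{and}\qquad\log(\sin\varphi/\varphi)\le-\varphi^2/6 .
\]

\emph{Step 1: the imaginary part of the control is small.} From \eqref{eq:G},
\[
\im G(b)=\ell\varphi-\alpha'\tan\varphi-b_2(\ell-\alpha)=g\tan\varphi-Lg(\ell-\alpha).
\]
This vanishes if $g=0$. Suppose $g>0$. Then $\ell-\alpha=g+\ell(1-\varrho)$. Moreover $\ell\varrho>1$, so $|\tan\varphi|=|\varphi|/\varrho\le\ell|\varphi|$. Hence
\[
-\im G(b)\ge Lg^2+g\ell\big(L\varphi^2/3-|\varphi|\big)\ge Lg^2-\frac{3g}{2L}.
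\]
Lemma~\ref{lem:tilt} and \eqref{eq:complex} give $\av{\im G(b)+Lgw}=\im\Lambda[b]\ge0$. So $\av{g^2}\le\av{gw}+\frac32L^{-2}\av g$, and by the Cauchy--Schwarz inequality $\av{g^2}^{1/2}\le\sqrt W+\frac32L^{-2}\sqrt T$. Choose $L^2=\sqrt{T/W}$. (If $W=0$, let $L\to\infty$ at the end.) By \eqref{eq:holder},
\begin{equation}\label{eq:step1}
\av{g^2+3b_2^2}\le C\sqrt{TW}.
\end{equation}

\emph{Step 2: the real part of the identity.} Since $|\lambda^b|=\alpha/\cos\varphi$, formula \eqref{eq:G} gives
\begin{equation}\label{eq:realpart}
\re G(b)=d(\ell,\lambda)+\ell\chi(b_1)-\Gamma,\qquad
\Gamma:=d(\ell,\alpha')+\ell\log\cos\varphi+b_2\alpha\tan\varphi .
\end{equation}
We claim that $\Gamma\le g^2+3b_2^2$. Note first that
\begin{equation}\label{eq:trig}
d(\ell,\ell\varrho)+\ell\log\cos\varphi=\ell\Big(\varrho-1+\log\frac{\sin\varphi}{\varphi}\Big)\le-\ell(1-\varrho)-\frac{\ell\varphi^2}6 .
\end{equation}
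If $g=0$, then $\alpha'=\ell\varrho$ and $b_2=0$, so $\Gamma\le0$. If $g>0$, then $\alpha'=\alpha>1$ and
\[
d(\ell,\alpha)-d(\ell,\ell\varrho)=\ell\log(1+g/\alpha)-g\le g(\ell-\alpha)\le g^2+\ell(1-\varrho).
\]
Also $\alpha|\tan\varphi|\le\ell\varrho|\tan\varphi|=\ell|\varphi|$. Adding these bounds to \eqref{eq:trig} gives $\Gamma\le g^2+\ell(b_2|\varphi|-\varphi^2/6)\le g^2+3b_2^2$, as claimed.

\emph{Step 3: comparison with two real fields.} The real part $b_1$ of the control is itself a control, with extra field $\re y_t$. Let
\[
\lambda^{\mathrm{slow}}=(1-b_1)\lambda^{b_1},\qquad\lambda^{\mathrm{fast}}=(1+b_1)\lambda^{-b_1}.
\]
By \eqref{eq:sym} and \eqref{eq:complex}, $\re\Lambda[b]\le\Lambda[b_1]=\Lambda[-b_1]$. Lemma~\ref{lem:tilt} therefore gives, for both signs,
\[
\av{\re G(b)+b_1w}\le\av{G(\pm b_1)\pm b_1w}+4\varepsilon n^2 .
\]
Substitute \eqref{eq:realpart} and \eqref{eq:Greal}. The terms $d(\ell,\lambda)$ cancel, and we obtain
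\begin{align*}
\av{d(\ell,\lambda^{\mathrm{slow}})}&\le\av\Gamma+4\varepsilon n^2,\\
\av{d(\ell,\lambda^{\mathrm{fast}})}+\av{\ell\big(\chi(b_1)-\chi(-b_1)\big)+2b_1w}&\le\av\Gamma+4\varepsilon n^2 .
\end{align*}
By Step~2, \eqref{eq:step1}, \eqref{eq:young} and \eqref{eq:holder}, both $\av{d(\ell,\lambda^{\mathrm{slow}})}$ and $\av{d(\ell,\lambda^{\mathrm{fast}})}$ are at most $C\sqrt{TW}+4\varepsilon n^2$.

\emph{Step 4: return to the untilted model.} By (FKG), $\lambda^{b_1}\ge\lambda^{-b_1}$. By (DSS), $\lambda^{b_1}+\lambda^{-b_1}\le2\lambda$. Hence $\lambda^{\mathrm{slow}}+\lambda^{\mathrm{fast}}\le2\lambda$, and
\[
(\ell-\lambda)_+^2\le\tfrac12(\ell-\lambda^{\mathrm{slow}})_+^2+\tfrac12(\ell-\lambda^{\mathrm{fast}})_+^2\le2d(\ell,\lambda^{\mathrm{slow}})+2d(\ell,\lambda^{\mathrm{fast}}).
\]
The left side does not depend on $\varepsilon$. Integrating and letting $\varepsilon\to0$ proves the lemma.
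\end{proof}

\section{Proof of Theorem~\ref{thm:gap}}\label{sec:gap}

In this section the hidden configuration always has the Gibbs law. We first reduce the theorem to a statement about one cluster. For a function $F$ of the spins of a system, let $F_S$ be its restriction to the configurations that are $+1$ on $S$. Write $F_S=F_S^{\mathrm{ev}}+F_S^{\mathrm{od}}$ for its even and odd parts under flipping all the spins of $U_\zeta$.

\begin{lemma}\label{lem:rooted}
For every system and every function $F$, we have $\Var\big(\E[F\mid S]\big)\le Cn^{1/3}\,\E\big[(F_S^{\mathrm{od}})^2\big]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Since $\Var F=\Var(\E[F\mid\omega])+\mathcal E(F)$, it suffices to show that $\Var(\E[F\mid\omega])\le Cn^{1/3}\mathcal E(F)$. We prove this for all induced subgraphs of $G$, by induction on their size, with the constant of Lemma~\ref{lem:rooted}.

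Replacing $F$ by its even part preserves $\E[F\mid\omega]$ and does not increase $\mathcal E(F)$. So assume that $F$ is even. We may then condition on $\sigma_r=+1$ for a fixed vertex $r$. Let $S\cup\{r\}$ be the cluster of $r$, and let $U'$ be the set of remaining vertices. Given $S$, the spins and open edges of $U'$ are those of the zero-field model on $U'$. Even and odd functions are orthogonal given $\omega$, so
\begin{align*}
\Var(\E[F\mid\omega])&=\Var(\E[F\mid S])+\E\,\Var_{U'}\big(\E[F_S^{\mathrm{ev}}\mid\omega]\big),\\
\mathcal E(F)&=\E\big[(F^{\mathrm{od}}_S)^2\big]+\E\,\mathcal E_{U'}(F_S^{\mathrm{ev}}).
\end{align*}
Lemma~\ref{lem:rooted} compares the first terms, and the induction hypothesis compares the second terms.
\end{proof}

The quantities in Lemma~\ref{lem:rooted} do not depend on the exploration rule. We will choose a rule adapted to $F$.

\subsection{Linear responses}

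Let $\E_t,\Var_t,\Cov_t,\kappa_t$ refer to the law $\mu_{U_t,h_t}$, and put $\nabla_tX=\Cov_t(X,s_t)/\lambda_t$. Given a linear function $Y_0$ of the spins and a bounded predictable real process $a$, define
\[
Y_t=Y_0+\int_0^ta_{t'}s_{t'}\,dt',\qquad c_t=\nabla_tY_t,\qquad\gamma_t=a_t-c_t .
\]
We call $a$ a \emph{flow}, $c$ its \emph{response} and $\gamma$ its \emph{source}. Unless stated otherwise $Y_0=0$.

Given $Y_0$ and a bounded predictable $\gamma$, the relation $a=\gamma+c$ is a Volterra equation for $a$. Its kernel $\Cov_t(s_{t'},s_t)/\lambda_t$ lies in $[0,1]$ by (FKG). So there is a unique solution, and $a$ and $c$ are linear and increasing in $\gamma$ and in the coefficients of $Y_0$. We write $\|c\|_q=(\sum_\rings|c_t|^q)^{1/q}$, and $\|\cdot\|_{L^q}$ for norms of random variables.

\begin{lemma}\label{lem:drift}
For every flow and every function $F$, the following processes are martingales:
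\begin{enumerate}
\item[(i)] $\Cov_t(F,Y_t)-\int_0^t(\nabla F)\,\gamma\,\lambda$;
\item[(ii)] $\Var_t(Y_t)-\int_0^t(a^2-\gamma^2)\,\lambda$;
\item[(iii)] $\kappa_t(Y_t)-\int_0^t\big(2c^3\lambda+3\gamma\,\kappa(Y,Y,s)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed function $X$, the martingale $\E_tX$ jumps by $\nabla_tX$ at a ring. So a smooth function $\Phi$ of a vector $z$ of conditional means, with jump vector $\Delta$, has drift $\lambda[\Phi(z+\Delta)-\Phi(z)-\Phi'(z)\Delta]$. It follows that $\Cov_t(X,X')$ has drift $-\lambda\nabla X\,\nabla X'$, and that $\kappa_t(X)$ has drift $2\lambda(\nabla X)^3-3\kappa(X,X,s)\nabla X$. The motion $dY_t=a_ts_t\,dt$ contributes the further drifts $a\lambda\nabla F$, $2a\lambda c$ and $3a\kappa(Y,Y,s)$ in the three cases.
\end{proof}

Part (ii) is a form of the fluctuation estimate of Aizenman, Kesten and Newman \cite{AKN}. Since $\kappa_\zeta(Y_\zeta)=0$ by symmetry, part (iii) shows that if the source vanishes after a stopping time $\theta$, then
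\begin{equation}\label{eq:cubic}
2\,\E\Big[\sum_{\rings>\theta}c^3\;\Big|\;\F_\theta\Big]=-\kappa_\theta(Y_\theta).
\end{equation}
This controls the response to a source that acts at a single time. The next construction does the same for a source that is spread over time.

\subsection{Sweeps}

Fix a system $(U,h)$ and $\eta\in(0,1/8]$. Let $x_t\in[0,1]$ be a predictable process with $\int x^2\lambda\,dt\le1$ on every history. A \emph{sweep} is the following initial part of an exploration. We split the field as $h_t=p_t+y_t$, starting from $p_0=h$ and $y_0=0$. The active vertex is the first one with $p_t>0$. Put $\lambda^p_t=1+m_{v_t}(p_t)$ and define $\rho_t$ by
\[
(1+\rho)\lambda^p=(1+\eta x)\lambda .
\]
By (FKG), $0\le\rho\le5/4$. At the active vertex, $p$ decreases at speed $1+\rho$ and $y$ increases at speed $\rho$. The field created at a ring is added to $p$. The sweep ends when $p=0$.

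\begin{lemma}\label{lem:sweep}
\begin{enumerate}
\item[(a)] Let $N^\circ$ be the number of rings in the sweep, and $N$ the total number of rings when it is continued to a complete exploration. Then $\E[N-N^\circ]\le10\eta\,n^{1/8}(\E N)^{7/8}$.
\item[(b)] Suppose that $x=0$ after a stopping time $\theta$ of the sweep. In any exploration that follows the sweep up to time $\theta$, the response $c$ to the source $x$ satisfies $\big\|\,\|c\|_3\big\|_{L^{5/2}}\le C\eta^{-1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be the law of the sweep when the clock rings at rate $(1+\rho)(1+s_t)$, all processes being the same functions of the observations. Under $Q$, in the time scale $(1+\rho)\,dt$, the process $(U_t,p_t)$ is a complete exploration of $(U,h)$. Its intensity in the original time scale is $(1+\rho)\lambda^p=(1+\eta x)\lambda$. So the observations have $Q$-density
\[
\mathcal L=\prod\nolimits_\rings(1+\eta x)\cdot\exp\Big(-\eta\int x\lambda\,dt\Big)
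\]
with respect to their true law. Let $M=\sum_\rings x-\int x\lambda\,dt$. Apply \eqref{eq:girsanov} with $f=e^x-1\le x+x^2$, and with $f=(1+\eta x)^{-5}-1\le-5\eta x+15\eta^2x^2$. This gives $\E e^M\le e$ and $\E\mathcal L^{-5}\le2$.

(a) By convexity, $\mathcal L\le e^{\eta M}\le1+8\eta e^{M/8}$. Hence $\|(\mathcal L-1)_+\|_{L^8}\le10\eta$. By Lemma~\ref{lem:explore}, $\E N=\E_QN^\circ$. Therefore
\[
\E[N-N^\circ]=\E[(\mathcal L-1)N^\circ]\le10\eta\,\|N^\circ\|_{L^{8/7}}\le10\eta\,n^{1/8}(\E N)^{7/8}.
\]

(b) Let $b=\rho/(1+\rho)$. In the $Q$-exploration, $b$ is a control with extra field $y_t$. In the notation of Lemma~\ref{lem:tilt}, its true and untilted intensities are both $\lambda^p$, its tilted intensity is $\lambda$, and the defect is zero. Write $\Lambda(z)$ for $\Lambda(zy)$ at the end of the sweep. Lemma~\ref{lem:tilt} gives
\[
\E_Q\Big[\sum_\rings\chi(b)-\Lambda(1)\Big]=\E_Q\int d\big(\lambda^p,(1-b)\lambda\big)(1+\rho)\,dt=\E_Q\int d\big((1+\eta x)\lambda,\lambda\big)dt\le\frac{\eta^2}2 .
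\]
Now $\chi(b)\ge b^2/2+b^3/3$. Lemma~\ref{lem:drift}(ii), applied to the flow $b$ in the $Q$-exploration, gives $\E_Q\Lambda''(0)\le\E_Q\sum_\rings b^2$. Moreover, by \eqref{eq:product},
\[
-\Lambda'''(1)=\sum_j\frac{4\vartheta_j^2(3-\vartheta_j)}{(1+\vartheta_j)^3}\le24\sum_j\big(\vartheta_j-\log(1+\vartheta_j)\big)=24\Big(\frac{\Lambda''(0)}2-\Lambda(1)\Big).
\]
So the variable $X=2\sum_\rings b^3-\Lambda'''(1)$, which is nonnegative by (GHS), satisfies
\begin{equation}\label{eq:X}
\E_QX\le12\eta^2 .
\end{equation}

Next regard $\rho$ as a flow in the true exploration. Its linear function $Y_t$ is $y_t\cdot\sigma$ up to an additive constant. By (GHS), $\Cov_t(Y_t,s_t)\le\lambda-\lambda^p$. So its response $c^\rho$ and its source $\gamma^\rho$ satisfy
\[
0\le c^\rho\le1-\lambda^p/\lambda\le b,\qquad\gamma^\rho=\rho-c^\rho\ge\eta x .
\]
At the end of the sweep the field is $y$, so the third cumulant of $Y$ is $\Lambda'''(1)$. Lemma~\ref{lem:drift}(iii) along the whole sweep, together with (GHS), gives
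\[
-\kappa_\theta(Y_\theta)\le\E\Big[2\sum_{\rings>\theta}b^3-\Lambda'''(1)\;\Big|\;\F_\theta\Big].
\]

Now take any exploration that follows the sweep up to $\theta$. Let $\tilde c$ be the response to the source $\gamma^\rho\Ind[t\le\theta]$. By monotonicity $0\le\eta c\le\tilde c$, and $\tilde c=c^\rho\le b$ up to time $\theta$. By \eqref{eq:cubic} and the last display,
\[
\E\big[\|\tilde c\|_3^3\mid\F_\theta\big]\le\E[X\mid\F_\theta]=\E_Q[X\mid\F_\theta],
\]
where the equality holds because $\mathcal L$ is $\F_\theta$-measurable. The inequalities of Jensen and H\"older, and \eqref{eq:X}, now give
\[
\E\|\tilde c\|_3^{5/2}\le\E_Q\big[\mathcal L^{-1}\,\E_Q[X\mid\F_\theta]^{5/6}\big]\le(\E\mathcal L^{-5})^{1/6}(\E_QX)^{5/6}\le C\eta^{5/3}.
\]
Dividing by $\eta^{5/2}$ proves (b).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rooted}}

Scale $F$ so that $\Var(\E[F\mid S])=1$. Let $\psi_t=\nabla_tF$ and $A_t=\int_0^t\psi^2\lambda$. The martingale $\E_tF$ has jumps $\psi_t$ and ends at $\E[F\mid S]$. Hence $\E A_\zeta=1$ for every exploration rule.

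\medskip\noindent\textbf{The exploration rule.}\ \ For $k\ge0$, \emph{epoch} $k$ begins when $A_t$ reaches $4^k-1$, and it lasts until the next epoch begins. Put $\tau_k=2^{k+1}$. During epoch $k$ we perform successive sweeps $j=0,1,2,\dots$, with
\[
\eta_j=2^{-j-12},\qquad x_t=\min\big(|\psi_t|/\tau_k,\,1\big).
\]
When the epoch ends, the current sweep is abandoned. For the purposes of Lemma~\ref{lem:sweep}, its process $x$ is zero from then on. We have $\int x^2\lambda\le1$ in each sweep, as required.

Since $A$ is bounded, there are finitely many epochs. A completed sweep without rings multiplies the field at each vertex by at most $5/9$. So the field tends to zero, and the rule defines a complete exploration. Let $k^*$ be the index of the last epoch. Then $4^{k^*}\le1+A_\zeta$, so
\begin{equation}\label{eq:epochs}
\E\,4^{k^*}\le2,\qquad\sum\nolimits_k4^k\Pr[k^*\ge k]\le3 .
\end{equation}

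Let $a$ be the flow with source $\psi$, and let $c$ be its response. We will show that
\begin{equation}\label{eq:goal}
\E\|c\|_2^2\le Cn^{1/3}.
\end{equation}
This suffices. By Lemma~\ref{lem:drift}(ii), $\E\Var_\zeta(Y_\zeta)\le\E\|a\|_2^2\le2+2\,\E\|c\|_2^2$. Given $\F_\zeta$, the function $Y_\zeta-\E_\zeta Y_\zeta$ is odd. So Lemma~\ref{lem:drift}(i) gives
\[
1=\E A_\zeta=\E\Cov_\zeta(F,Y_\zeta)\le\E\big[(F_S^{\mathrm{od}})^2\big]^{1/2}\,\big(\E\Var_\zeta Y_\zeta\big)^{1/2},
\]
and the lemma follows.

\medskip\noindent\textbf{One epoch.}\ \ Let $c^{k,j}$ be the response to the source $x$ restricted to sweep $j$ of epoch $k$. Let $\hat c^k$ be the response to the source $f^k=(|\psi|-\tau_k)_+$ restricted to epoch $k$. By linearity and monotonicity,
\[
\|c\|_2\le\sum_{k\le k^*}\Xi_k,\qquad\text{where }\Xi_k=\tau_k\sum_j\|c^{k,j}\|_2+\|\hat c^k\|_2 .
\]
Condition on the history at the start of epoch $k$. Let $R_j$ be the number of rings after the start of sweep $j$ of this epoch, with $R_j=0$ if that sweep never starts. Sweep $j+1$ starts only if sweep $j$ is completed. So Lemma~\ref{lem:sweep}(a) and Jensen's inequality give $\E R_{j+1}\le10\eta_jn^{1/8}(\E R_j)^{7/8}$. By induction $\E R_j\le2^{-8j}n$.

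By H\"older's inequality, $\|c^{k,j}\|_2\le R_j^{1/6}\|c^{k,j}\|_3$. Define $q>2$ by $1/q=1/12+2/5$. Since $R_j\le n$, Lemma~\ref{lem:sweep}(b) gives
\[
\big\|\,\|c^{k,j}\|_2\big\|_{L^q}\le(\E R_j^2)^{1/12}\cdot C\eta_j^{-1/3}\le Cn^{1/6}\,2^{-2j/3}\,2^{j/3},
\]
which is summable in $j$.

For $\hat c^k$, note that $\int f^k\,dt\le\int\psi^2/\tau_k\,dt\le\tau_k$, the integrals being over epoch $k$. By linearity, $\hat c^k=\int f^k_t\,c^{(t)}\,dt$, where $c^{(t)}$ is the response of the flow that starts at time $t$ from the linear function $s_t$ and has no source. By \eqref{eq:cubic}, $\E[\|c^{(t)}\|_3^3\mid\F_t]=-\kappa_t(s_t)/2\le1$. Hence, by the inequalities of Minkowski and Jensen,
\[
\E\|\hat c^k\|_3^3\le\tau_k^2\;\E\int f^k_t\,\|c^{(t)}\|_3^3\,dt\le\tau_k^3 .
\]
Also $\|\hat c^k\|_2\le n^{1/6}\|\hat c^k\|_3$. Altogether, $z_k=\Xi_k/(2^kn^{1/6})$ has conditional $L^q$ norm at most $C$. Removing the conditioning, $\E z_k^q\le C\Pr[k^*\ge k]$.

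\medskip\noindent\textbf{Summing over epochs.}\ \ Since $q>2$, H\"older's inequality gives
\[
\sum_{k\le k^*}2^kz_k\le C\Big(\sum_k4^kz_k^q\Big)^{1/q}\,2^{k^*(1-2/q)} .
\]
Square this, take expectations, and use H\"older's inequality once more together with \eqref{eq:epochs}:
\[
\E\|c\|_2^2\le Cn^{1/3}\Big(\sum_k4^k\,\E z_k^q\Big)^{2/q}\big(\E\,4^{k^*}\big)^{1-2/q}\le Cn^{1/3}.
\]
This is \eqref{eq:goal}, and the proof is complete. \qed

\end{document}
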